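\documentclass[a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\title{High-order product formulas with quasi-polynomially many exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A product formula of order $p$ is a product of exponentials of single non-commuting variables that agrees with the exponential of their sum up to degree $p$. It can be read as a word with real multiplicities that is $p$-binomially equivalent to a perfectly mixed word.

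Product formulas are basic tools in numerical integration and quantum simulation. The constructions of Suzuki and Yoshida reach every order, but with a number of factors exponential in $p$. To our knowledge, it has remained open whether exponential growth is necessary.

We show that it is not: $p^{\log_2p+5}$ exponentials per variable suffice, while more than $p^2/8$ exponentials are always needed. The overhead of simulating a Hamiltonian to precision $\varepsilon$ by product formulas thereby drops from $\exp(O(\sqrt{\log(1/\varepsilon)}))$ to $\exp(O((\log\log(1/\varepsilon))^2))$. One step of the proof resembles a block-counting argument used for generalized Thue--Morse words. These words also yield formulas of every order whose coefficients lie arbitrarily close to the positive real axis.
\end{abstract}

\tableofcontents

\section{Introduction}

The Lie--Trotter formula approximates $e^{t(A+B)}$ by $e^{tA}e^{tB}$, with an error of order $t^2$. Longer products can be more accurate. Under the name of \emph{splitting methods} they are used in celestial mechanics, in molecular dynamics and for partial differential equations; see the survey~\cite{BCM}. They also give the simplest algorithms for simulating a quantum system on a quantum computer~\cite{BACS,CSTWZ}. In each setting, the cost of a step is the number of exponentials. This article studies how that number must grow with the accuracy.

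Let $q\geqslant2$, let $\mathcal A=\{A_1,\ldots,A_q\}$ be an alphabet, and put $H=A_1+\cdots+A_q$. When $q=2$, the letters are called $A$ and $B$. We work with formal series over $\C$ in these non-commuting letters. We write $P\equiv_kQ$ if every word of length at most $k$ has the same coefficient in $P$ and in $Q$.

\begin{definition}
A \emph{product formula} of \emph{length} $L$ is an expression
\[
S=e^{c_1X_1}e^{c_2X_2}\cdots e^{c_LX_L},\qquad X_j\in\mathcal A,\quad c_j\in\C.
\]
It is \emph{real} if all $c_j$ are real, and it has \emph{order} $p$ if $S\equiv_pe^H$. Its \emph{weight} is $\|S\|=\frac1q\sum_j|c_j|$. We let $L_q(p)$ denote the least length of a real product formula of order $p$.
\end{definition}

A formula of order $p\geqslant1$ has weight at least $1$, with equality exactly when all its coefficients are non-negative reals.

This notion is close to one from combinatorics on words. Two words $w$ and $w'$ are \emph{$k$-binomially equivalent} if each word of length at most $k$ occurs equally often in both as a subsequence~\cite{RS}. The number of occurrences of $u$ in $w=w_1\cdots w_n$ is the coefficient of $u$ in $(1+w_1)\cdots(1+w_n)$. The substitution $X\mapsto e^X-1$ and its inverse both preserve $\equiv_k$. Hence $w$ and $w'$ are $k$-binomially equivalent if and only if
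\[
e^{w_1}\cdots e^{w_n}\equiv_ke^{w'_1}\cdots e^{w'_n}.
\]
A product formula is thus a word with multiplicities, and its order measures how well it imitates the perfectly mixed word $e^H$.

\subsection{Previously known results on product formulas}

Formulas of every order are obtained by concatenating a few rescaled copies of a formula of lower order. Each round gains two orders.

\begin{theorem}[\cite{CG,Suz90,Yos}]\label{thm:triple}
For every even $p\geqslant2$, we have $L_2(p)\leqslant2\cdot3^{p/2-1}+1$.
\end{theorem}

Shorter formulas have been found in small orders by solving the order conditions numerically~\cite{BCM}. For two letters, the number of conditions in degree $p$ is asymptotic to $2^p/p$. So this approach also points to exponential length, and we know of no subexponential bound on $L_2(p)$.

The exponential cost has a well-known consequence. With the best choice of order, Suzuki's formulas~\cite{Suz91} simulate a Hamiltonian for a normalized time $\tau$, to precision $\varepsilon$, with
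\begin{equation}\label{eq:bacs}
q\,\tau\exp\Bigl(O\bigl(\sqrt{\log(\tau/\varepsilon)}\bigr)\Bigr)
\end{equation}
exponentials~\cite{BACS}. Polylogarithmic overhead is known only by other methods, such as multiproduct formulas~\cite{LKW} or quantum signal processing~\cite{LC}, which use auxiliary qubits and controlled operations.

A second obstacle concerns signs.

\begin{theorem}[\cite{Sheng,Suz91}]\label{thm:sheng}
Every real product formula of order $3$ has a negative coefficient.
\end{theorem}

Negative times cannot be used for parabolic equations, but complex times with positive real part can. Such formulas were constructed up to order $14$ in~\cite{CCDV,HO} and in order $16$ in~\cite{BCCM}, where their existence in all orders was left open. Beauchard, Busnot Laurent and Marbach~\cite{BBM} obtained all orders with positive coefficients for $A$ and unrestricted complex coefficients for $B$.

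\subsection{Main results}

Our main result shows that exponential length is not necessary.

\begin{theorem}\label{thm:main}
Let $q\geqslant2$.
\begin{enumerate}
\item For every $p\geqslant1$, we have $L_q(p)\leqslant q\,p^{\log_2p+5}$.
\item Fix $\eta\in(0,1]$. There are real formulas of every order $p$ with weight at most $1+\eta$ and length at most $q\,p^{(1+o(1))\log_2p}$. The term $o(1)$ does not depend on $q$.
\end{enumerate}
\end{theorem}

By the second item, the negative steps required by Theorem~\ref{thm:sheng} may have arbitrarily small total size. We deduce the following improvement of~\eqref{eq:bacs}.

\begin{corollary}\label{cor:sim}
Let $H_1,\ldots,H_q$ be self-adjoint operators of norm at most $\Lambda$, where $\Lambda>0$. Let $t>0$, $0<\varepsilon<1$ and $\tau=\lceil2q\Lambda t\rceil$. Then $e^{-it(H_1+\cdots+H_q)}$ is within $\varepsilon$, in operator norm, of a product of at most
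\[
q\,\tau\exp\Bigl(O\bigl((\log\log(4\tau/\varepsilon))^2\bigr)\Bigr)
\]
operators $e^{-icH_j}$ with $c$ real. The indices $j$ and the numbers $c$ depend only on $q,\Lambda,t,\varepsilon$.
\end{corollary}

In the other direction, linear length is impossible.

\begin{theorem}\label{thm:lower}
Every product formula of order $p$, real or complex, has length greater than $p^2/8$.
\end{theorem}

We do not decide whether $L_q(p)$ is bounded by a polynomial in $p$. Our last result answers the question on complex coefficients, for two letters.

\begin{theorem}\label{thm:forward}
For all $p\geqslant1$ and $\varepsilon>0$, there exist an integer $M$ and complex numbers $u_1,\ldots,u_M$ with $|u_j|<\varepsilon$ such that
\[
e^{A/M}e^{(1+u_1)B/M}\cdots e^{A/M}e^{(1+u_M)B/M}\equiv_pe^{A+B}.
\]
In particular, there are formulas of every order whose coefficients all have positive real part.
\end{theorem}

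No bound on $M$ is claimed here.

\begin{example}
Table~\ref{tab:lengths} compares the formulas built for Theorem~\ref{thm:main}(1) with those of Theorem~\ref{thm:triple}, for two letters. The gain is asymptotic, and it is not relevant to the small orders used in practice.
\begin{table}[h]
\[
\begin{array}{l|ccccc}
p&15&31&63&127&255\\ \hline
\text{Theorem~\ref{thm:triple}, order }p+1&4.4\cdot10^{3}&2.9\cdot10^{7}&1.2\cdot10^{15}&2.3\cdot10^{30}&7.9\cdot10^{60}\\
\text{this paper, order }p&9.2\cdot10^{6}&2.8\cdot10^{10}&3.3\cdot10^{14}&1.6\cdot10^{19}&3.2\cdot10^{24}
\end{array}
\]
\caption{Rounded numbers of exponentials.}\label{tab:lengths}
\end{table}
\end{example}

\section{Main Steps of the Proofs}\label{sec:strategy}

Our first step resembles the way Golafshan, Rigo and Whiteland count subwords of generalized Thue--Morse words~\cite[Section~4]{GRW}. Let
\[
\sigma_m\colon i\mapsto i\,(i+1)\cdots(i+m-1)
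\]
be the Thue--Morse morphism over $\mathbb Z/m\mathbb Z$. The blocks $\sigma_m^k(i)$ are pairwise $k$-binomially equivalent. So, when two concatenations of blocks are compared, the occurrences with at most $k$ letters in each block cancel. For the short subwords considered there, each remaining occurrence has more than $k$ letters in exactly one block. Its contribution is an explicit function of that block and of its position.

This description stays valid for all subwords of length at most $2k+1$ (Lemma~\ref{lem:block}). In that range the error of a concatenation is \emph{linear} in the errors of its blocks, and \emph{polynomial} in their positions. We can therefore try to cancel $k+1$ degrees in one round, instead of one or two.

For a series $P$ and a scalar $\lambda$, let $P(\lambda)$ be obtained by multiplying every letter by $\lambda$. If $S$ is a product formula, then so are $S(\lambda)$ and $S^{-1}$. They have the same length as $S$, and their weights are $|\lambda|\,\|S\|$ and $\|S\|$.

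\begin{proposition}\label{pro:double}
Let $S$ be a real formula of order $k\geqslant1$, and let $N$ be a positive multiple of $k$. There is a real formula $S'$ of order $2k+1$ that is a product of
\[
N+6(k+1)(2k+1)
\]
factors of the form $S(\lambda)^{\pm1}$, and that satisfies
\[
\|S'\|\leqslant\bigl(1+256\,(k+1)^2N^{-k/(k+1)}\bigr)\,\|S\|.
\]
\end{proposition}

About $\log_2p$ rounds, each of polynomial cost, then give Theorem~\ref{thm:main}. There are two difficulties in proving the proposition.

First, the error $Se^{-H}$ is not a product formula, so we cannot simply multiply by its inverse. We use instead the \emph{defect} $D=S\,S(1/2)^{-2}$, which is one. In Section~\ref{sec:defect}, the error of $S(1/N)^N$ is written as a linear combination of the homogeneous parts of $D$, placed at $k+1$ positions.

Second, the coefficients of this combination are real numbers, whereas a block can only be used an integer number of times. In Section~\ref{sec:double}, they are realized as differences of power sums of scaling factors.

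Sections~\ref{sec:lower} and~\ref{sec:forward} prove Theorems~\ref{thm:lower} and~\ref{thm:forward}. They do not depend on Proposition~\ref{pro:double}.

\begin{remark}
Dud\'ik and Schulman~\cite{DS} used the scarcity of deviating blocks to multiply the degree of equivalence at polynomial cost. They obtained distinct $k$-binomially equivalent words of length $\exp(O(\log^2k))$; see also~\cite{Angal}. Our recursion has the same shape as theirs. They find two words with equal errors by the pigeonhole principle, while here the error has to vanish.

Linearity of errors up to twice the order also appears in extrapolation methods~\cite{CM}. The defect is a form of Runge's step-halving error estimate. Insertion between copies of a block, with weights given by a quadrature rule, is used for fair dice in~\cite{GHR}.
\end{remark}

\section{Preliminary Results}\label{sec:prelim}

For a series $F$ and a scalar $s$, put
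\[
\Theta^sF=e^{sH}Fe^{-sH}=\sum_{n\geqslant0}\frac{s^n}{n!}\ad_H^nF,
\qquad\text{where }\ad_HF=HF-FH.
\]
The next lemma is an analogue of the block-counting argument, in the form that we need.

\begin{lemma}\label{lem:block}
Let $k\geqslant0$. For $1\leqslant l\leqslant n$, let $V_l=(1+F_l)e^{t_lH}$ with $F_l\equiv_k0$, and put $s_l=t_1+\cdots+t_{l-1}$. Then
\[
V_1\cdots V_n\equiv_{2k+1}\Bigl(1+\sum_{l=1}^n\Theta^{s_l}F_l\Bigr)e^{(t_1+\cdots+t_n)H}.
\]
\end{lemma}

\begin{proof}
Moving the exponentials to the right gives
\[
V_1\cdots V_n=(1+\Theta^{s_1}F_1)\cdots(1+\Theta^{s_n}F_n)\,e^{(t_1+\cdots+t_n)H}.
\]
A product of two or more of the series $\Theta^{s_l}F_l$ only involves words of length at least $2k+2$.
\end{proof}

\begin{lemma}\label{lem:lagrange}
Let $k\geqslant1$, and let $\ell_0,\ldots,\ell_k$ be the Lagrange polynomials of the nodes $0,1/k,\ldots,1$. Then $|\ell_j(s)|\leqslant2^k$ for $s\in[0,1]$. Moreover, if $F\equiv_k0$, then
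\[
\Theta^sF\equiv_{2k+1}\sum_{j=0}^k\ell_j(s)\,\Theta^{j/k}F.
\]
\end{lemma}

\begin{proof}
We have $\ell_j(s)=\prod_{i\neq j}(ks-i)/(j-i)$. Choose an integer $0\leqslant a\leqslant k-1$ with $ks\in[a,a+1]$. The distances from $ks$ to $0,\ldots,k$ are bounded by the numbers $a+1,\ldots,1$ and $1,\ldots,k-a$. So the numerator is at most $(a+1)!\,(k-a)!\leqslant k!$ in absolute value, and $|\ell_j(s)|\leqslant\binom kj\leqslant2^k$.

If $F\equiv_k0$, then $\ad_H^nF\equiv_{2k+1}0$ for $n>k$. Up to degree $2k+1$, the series $\Theta^sF$ is thus a polynomial in $s$ of degree at most $k$.
\end{proof}

The proof of the third lemma is postponed to Section~\ref{sec:power}.

\begin{lemma}\label{lem:power}
Let $y_1,\ldots,y_r$ be real numbers with $\sum_d|y_d|<4^{-r}$. There exist $\lambda_1,\ldots,\lambda_r$ and $\mu_1,\ldots,\mu_r$ in $[-1,1]$ such that
\[
\sum_{i=1}^r\lambda_i^d-\sum_{i=1}^r\mu_i^d=y_d\qquad(1\leqslant d\leqslant r).
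\]
\end{lemma}

\section{Recovering the Error from the Defect}\label{sec:defect}

In this section and the next, $S$ is a real formula of order $k\geqslant1$, and $\equiv$ stands for $\equiv_{2k+1}$. Write $S=(1+E)e^H$, so that $E\equiv_k0$. By Lemma~\ref{lem:block}, for every $n\geqslant1$,
\begin{equation}\label{eq:R}
S(1/n)^n\equiv(1+R_n)e^H,\qquad\text{where }R_n=\sum_{l=0}^{n-1}\Theta^{l/n}E(1/n).
\end{equation}

\begin{definition}
The \emph{defect} of $S$ is the product formula $D=S\,S(1/2)^{-2}$. We write $D=1+\Delta$, and we let $\Delta_d$ be the homogeneous part of degree $d$ of $\Delta$.
\end{definition}

By~\eqref{eq:R}, we have $D\equiv(1+E)(1+R_2)^{-1}\equiv1+E-R_2$. Hence $\Delta\equiv_k0$, and rescaling gives
\begin{equation}\label{eq:Delta}
\Delta(\lambda)\equiv\sum_{d=k+1}^{2k+1}\lambda^d\Delta_d\equiv E(\lambda)-E(\lambda/2)-\Theta^{\lambda/2}E(\lambda/2).
\end{equation}

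\begin{example}
For $S=e^Ae^B$ and $k=1$, the parts of degree $2$ of $E$ and $\Delta$ are $\frac12(AB-BA)$ and $\frac14(AB-BA)$.
\end{example}

\begin{proposition}\label{pro:defect}
For every $N\geqslant1$, there are real numbers $c_{j,d}$ with $|c_{j,d}|\leqslant2^{k+1}N^{1-d}$ such that
\[
R_N\equiv\sum_{j=0}^k\ \sum_{d=k+1}^{2k+1}c_{j,d}\,\Theta^{j/k}\Delta_d.
\]
\end{proposition}

\begin{proof}
Take $\lambda=1/n$ in~\eqref{eq:Delta}, apply $\Theta^{l/n}$, and sum over $0\leqslant l<n$. This gives
\[
\sum_{l=0}^{n-1}\Theta^{l/n}\Delta(1/n)\equiv R_n-R_{2n}.
\]
Each coefficient of $R_n$ is a sum of $n$ terms of size $O(n^{-k-1})$, so it tends to $0$ as $n\to\infty$. Summing over $n=N,2N,4N,\ldots$, we obtain
\[
R_N\equiv\sum_{n\in\{N,2N,4N,\ldots\}}\ \sum_{l=0}^{n-1}\ \sum_{d=k+1}^{2k+1}n^{-d}\,\Theta^{l/n}\Delta_d.
\]
By Lemma~\ref{lem:lagrange}, the required identity holds with
\[
c_{j,d}=\sum_{n\in\{N,2N,4N,\ldots\}}n^{-d}\sum_{l=0}^{n-1}\ell_j(l/n).
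\]
Since $d\geqslant2$, this series converges absolutely, and $|c_{j,d}|\leqslant2^k\sum_{i\geqslant0}(2^iN)^{1-d}\leqslant2^{k+1}N^{1-d}$.
\end{proof}

\section{Doubling the Order}\label{sec:double}

\subsection{One round}

\begin{proof}[Proof of Proposition~\ref{pro:double}]
Put $r=2k+1$, $K=32N^{1/(k+1)}$ and $\rho=K/N$. Let $c_{j,d}$ be given by Proposition~\ref{pro:defect}.

Fix $j\in\{0,\ldots,k\}$. Set $y_d=0$ for $d\leqslant k$, and $y_d=-c_{j,d}\,\rho^{-d}$ for $k<d\leqslant r$. Then $|y_d|\leqslant2^{k+1}NK^{-d}$. As $K\geqslant2$, we get
\[
\sum_{d=1}^r|y_d|\leqslant2^{k+2}NK^{-k-1}=2\cdot16^{-k-1}<4^{-r}.
\]
Let $\lambda_i,\mu_i\in[-1,1]$ be given by Lemma~\ref{lem:power}, and define the real formula
\[
G_j=\prod_{i=1}^rD(\rho\lambda_i)\,D(\rho\mu_i)^{-1}.
\]
Since $\Delta\equiv_k0$, we have $D(\lambda)^{\pm1}\equiv1\pm\Delta(\lambda)$. Therefore $G_j\equiv_k1$ and
\begin{equation}\label{eq:G}
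G_j\equiv1+\sum_{d=k+1}^{r}\rho^d\Bigl(\sum_i\lambda_i^d-\sum_i\mu_i^d\Bigr)\Delta_d
=1-\sum_{d=k+1}^{r}c_{j,d}\,\Delta_d.
\end{equation}

We now insert these corrections at regular intervals in $S(1/N)^N$:
\[
S'=G_0\;S(1/N)^{N/k}\;G_1\;S(1/N)^{N/k}\cdots S(1/N)^{N/k}\;G_k.
\]
Apply Lemma~\ref{lem:block}, with $t_l=1/N$ for the copies of $S(1/N)$ and $t_l=0$ for the corrections. The copies of $S(1/N)$ are at positions $0,1/N,\ldots,(N-1)/N$, and $G_j$ is at position $j/k$. Hence
\[
S'\equiv\Bigl(1+R_N+\sum_{j=0}^k\Theta^{j/k}(G_j-1)\Bigr)e^H\equiv e^H,
\]
by~\eqref{eq:G} and Proposition~\ref{pro:defect}. So $S'$ has order $2k+1$.

The corrections contain $2(k+1)(2k+1)$ rescaled defects or inverses of defects. Each consists of three factors $S(\lambda)^{\pm1}$ and has weight at most $2\rho\|S\|$. This gives the stated number of factors, and
\[
\|S'\|\leqslant\bigl(1+4\rho(k+1)(2k+1)\bigr)\|S\|\leqslant\bigl(1+256\,(k+1)^2N^{-k/(k+1)}\bigr)\|S\|.\qedhere
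\]
\end{proof}

\subsection{Iterating the construction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The formula $S_1=e^{A_1}\cdots e^{A_q}$ has order $1$, length $q$ and weight $1$. From a formula $S_s$ of order $k=2^s-1$, Proposition~\ref{pro:double} produces a formula $S_{s+1}$ of order $2^{s+1}-1$. We stop at $S_n$, where $n=\lceil\log_2(p+1)\rceil$. This formula has order $p$, and $2^{n-1}\leqslant p$.

For the first item, take $N=k$ in each round. Round $s$ multiplies the length by
\[
k+6(k+1)(2k+1)\leqslant12(k+1)^2=12\cdot4^s.
\]
The length of $S_n$ is thus at most
\[
q\,12^{n-1}2^{n(n-1)}\leqslant q\,p^{\log_212}\,p^{n}\leqslant q\,p^{\log_2p+5}.
\]

For the second item, let $N$ in round $s$ be the least multiple of $k$ with $N^{k/(k+1)}\geqslant1024\cdot4^ss^2/\eta$. This round multiplies the weight by at most $1+\eta/(4s^2)$. Hence $\|S_n\|\leqslant e^{\eta\pi^2/24}\leqslant1+\eta$. Since $(4^ss^2)^{1/(2^s-1)}$ is bounded, we have $N=O_\eta(4^ss^2)$. The length of $S_n$ is therefore at most $q\,2^{n^2+O_\eta(n\log n)}$, which is $q\,p^{(1+o(1))\log_2p}$.
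\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sim}]
Let $p=\lceil\log_2(4\tau/\varepsilon)\rceil$. Take $S$ of order $p$ and weight at most $2$ from Theorem~\ref{thm:main}(2). Substitute $-i(t/\tau)H_j$ for $A_j$. The part of degree $n$ of $S$ then has norm at most $(2q\Lambda t/\tau)^n/n!\leqslant1/n!$, and the same bound holds for $e^H$. The two resulting unitary operators differ by at most
\[
2\sum_{n>p}\frac1{n!}\leqslant\frac4{(p+1)!}\leqslant2^{2-p}.
\]
Their $\tau$-th powers differ by at most $2^{2-p}\tau\leqslant\varepsilon$. The product $S^\tau$ has $q\,\tau\exp(O(\log^2p))$ factors.
\end{proof}

\section{A Quadratic Lower Bound}\label{sec:lower}

We view a product formula as a lattice-like path in the plane, and adapt the classical lower bound for the number of nodes of a cubature rule~\cite{Stroud}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Setting the other letters to zero, we may assume that $q=2$. Let $S=e^{c_1X_1}\cdots e^{c_LX_L}$ have order $p\geqslant1$. Put $z_0=(0,0)$. Let $z_j=(x_j,y_j)$ be $z_{j-1}+(c_j,0)$ if $X_j=A$, and $z_{j-1}+(0,c_j)$ if $X_j=B$. Then $z_L=(1,1)$.

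Substitute
\[
A\mapsto\begin{pmatrix}\alpha&1\\0&0\end{pmatrix},\qquad
B\mapsto\begin{pmatrix}\beta&0\\0&0\end{pmatrix}.
\]
The upper right entries of $S$ and $e^{A+B}$ become
\[
\sum_{j:\,X_j=A}\int_{x_{j-1}}^{x_j}e^{\alpha x+\beta y_j}\,dx
\qquad\text{and}\qquad
\int_0^1e^{(\alpha+\beta)s}\,ds.
\]
A word of length $d\geqslant1$ contributes a homogeneous polynomial of degree $d-1$ in $\alpha,\beta$ to this entry. So the two expressions agree up to degree $p-1$. Comparing coefficients, we find that every polynomial $F(x,y)$ of degree at most $p$ satisfies
\begin{equation}\label{eq:cub}
\sum_{j:\,X_j=A}\bigl(F(z_j)-F(z_{j-1})\bigr)=\int_0^1\frac{\partial F}{\partial x}(s,s)\,ds.
\end{equation}

Let $r=\lfloor(p-1)/2\rfloor$, and suppose that $L-1<\binom{r+2}2$. Then some non-zero polynomial of degree at most $r$ vanishes at $z_1,\ldots,z_{L-1}$. Divide it by the largest possible power of $x-y$. The quotient $Q$ vanishes at every $z_j$ off the diagonal, and $Q(s,s)$ is not identically zero.

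Let $\overline Q$ be the polynomial with conjugate coefficients, and put $F=(x-y)\,Q\,\overline Q$. It has degree at most $p$ and vanishes at all of $z_0,\ldots,z_L$. The left side of~\eqref{eq:cub} is zero, while the right side is $\int_0^1|Q(s,s)|^2ds>0$. This contradiction shows that $L>\binom{r+2}2\geqslant p^2/8$.
\end{proof}

\section{Thue--Morse Words and Forward Formulas}\label{sec:forward}

Let $q=2$, and fix $p$ and $\varepsilon$. In this section all words of length greater than $p$ are set to zero. The complex Lie algebra $\mathfrak g$ generated by $A$ and $B$ is then nilpotent. Let $\mathfrak n$ be its ideal generated by $B$. The group $\mathcal N=\exp\mathfrak n$ consists of the elements of $\exp\mathfrak g$ in which $A$ has coefficient zero. We write $\Ad_gF=gFg^{-1}$.

Call a finite sequence $u=(u_1,\ldots,u_r)$ of complex numbers \emph{small} if $|u_i|<\varepsilon$ for all $i$. Put
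\[
X(v)=e^{H+vB},\qquad W(u)=X(u_1)\cdots X(u_r),\qquad\Phi_r(u)=W(u)e^{-rH}\in\mathcal N.
\]
We first find a small sequence at which $\Phi_r$ is a submersion. We then extend it, along a Thue--Morse word, so that the value becomes $1$. These two steps follow controllability arguments of Krener~\cite{Krener} and Sussmann~\cite{Sussmann}, which were brought to splitting methods in~\cite{BBM}. The point here is to perform them around $H$ rather than around $A$. The blocks $X(v)$ can then be replaced by Lie--Trotter products.

\begin{lemma}\label{lem:sub}
There is a small sequence $u=(u_1,\ldots,u_r)$ at which $\Phi_r$ is a submersion onto $\mathcal N$.
\end{lemma}

\begin{proof}
Let $\xi(v)=X'(v)X(v)^{-1}\in\mathfrak n$. The image of the differential of $\Phi_r$ at $u$, translated on the right to the identity, is the span $V(u)$ of the vectors
\[
\Ad_{W(u_1,\ldots,u_{i-1})}\xi(u_i),\qquad1\leqslant i\leqslant r.
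\]
Choose a small sequence $u$, of any length, for which $\dim V(u)$ is maximal. Let $\mathfrak s$ be the span of all $\Ad_{W(w)}\xi(0)$, where $w$ ranges over the small sequences, including the empty one. Appending $w$ and then $0$ to $u$ cannot enlarge $V(u)$. Hence $V(u)$ contains $\Ad_{W(u)}\mathfrak s$.

For $|v|<\varepsilon$, the space $\mathfrak s$ is stable under the unipotent operator $\Ad_{X(v)}$, and hence under its logarithm $\ad_{H+vB}$. So it is stable under $\ad_H$ and $\ad_B$. It contains
\[
\xi(0)=\sum_{n\geqslant0}\frac{\ad_H^nB}{(n+1)!}.
\]
The operator applied to $B$ here has an inverse that is a polynomial in $\ad_H$, so $B\in\mathfrak s$. Thus $\mathfrak s=\mathfrak n$ and $V(u)=\mathfrak n$.
\end{proof}

\begin{lemma}\label{lem:tm}
Every non-empty small sequence $u$ is a prefix of a small sequence $u^*$, of some length $T$, such that $\Phi_T(u^*)=1$.
\end{lemma}

\begin{proof}
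Let $r$ be the length of $u$, let $m=p+1$, and let $\zeta$ be a primitive $m$-th root of unity. Let $\omega$ be the algebra automorphism with $\omega(H)=H$ and $\omega(B)=\zeta B$. Then $\omega(X(v))=X(\zeta v)$.

Let $u^{(k)}$ be obtained from $\sigma_m^k(0)$ by replacing each letter $i$ with the sequence $\zeta^iu$. It is small, it has length $rm^k$, and it begins with $u$. The products $W_k=W(u^{(k)})$ satisfy
\[
W_{k+1}=W_k\,\omega(W_k)\cdots\omega^{m-1}(W_k).
\]
We show by induction that $W_k\equiv_ke^{rm^kH}$ for $0\leqslant k\leqslant p$. The case $k=0$ is clear.

Let $k<p$ and write $W_k=(1+F)e^{rm^kH}$ with $F\equiv_k0$. Expand $F$ in words over $H$ and $B$. Setting $B=0$ while fixing $H$ sends each $X(v)$ to $e^H$, so every word in this expansion contains $B$. The number of occurrences of $B$ is thus between $1$ and $m-1$, and $\sum_{i=0}^{m-1}\omega^i(F)=0$. Since $\Theta^s\omega^i(F)\equiv_{k+1}\omega^i(F)$, Lemma~\ref{lem:block} gives $W_{k+1}\equiv_{k+1}e^{rm^{k+1}H}$.

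The sequence $u^*=u^{(p)}$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forward}]
Apply Lemma~\ref{lem:tm} to the sequence of Lemma~\ref{lem:sub}. Then $\Phi_T(u^*)=1$. Moreover, $\Phi_T$ is a submersion at $u^*$, because $V(u^*)$ contains $V(u)$.

By the Baker--Campbell--Hausdorff formula,
\[
Z_h(v)=h^{-1}\log\bigl(e^{hA}e^{h(1+v)B}\bigr)
\]
is a polynomial in $h$ and $v$ with values in $H+\mathfrak n$, and $Z_0(v)=H+vB$. So
\[
\Psi(h,v_1,\ldots,v_T)=e^{Z_h(v_1)}\cdots e^{Z_h(v_T)}e^{-TH}
\]
is a holomorphic map to $\mathcal N$, with $\Psi(0,\cdot)=\Phi_T$. By the implicit function theorem, for every $h$ close enough to $0$ there is a small sequence $v$ with $\Psi(h,v)=1$. Take $h=1/n$ for a large integer $n$. We obtain
\[
\prod_{i=1}^T\bigl(e^{A/n}e^{(1+v_i)B/n}\bigr)^n\equiv_pe^{TH}.
\]
Dividing both letters by $T$ gives the theorem, with $M=nT$.
\end{proof}

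\section{Proof of Lemma~\ref{lem:power}}\label{sec:power}

We use Chebyshev's method of constructing a polynomial from the power sums of its roots.

\begin{proof}
Let $C(x)=\prod_{i=1}^r(x-\mu_i)$ be the monic Chebyshev polynomial of degree $r$. Its roots $\mu_i$ lie in $(-1,1)$, and it takes the values $\pm2^{1-r}$, with alternating signs, at $r+1$ points of $[-1,1]$. Put $Y=\sum_d|y_d|$ and
\[
g(z)=\exp\Bigl(-\sum_{d=1}^r\frac{y_d}d\,z^d\Bigr)=1+\sum_{n\geqslant1}g_nz^n.
\]
As $Y<1$, we have $\sum_{n\geqslant1}|g_n|\leqslant e^Y-1\leqslant2Y$.

Let $P(x)$ be the polynomial part of $C(x)g(1/x)$. It is real and monic of degree $r$. Let $\lambda_1,\ldots,\lambda_r$ be its complex roots. By construction,
\[
\prod_{i=1}^r(1-\lambda_iz)=g(z)\prod_{i=1}^r(1-\mu_iz)+O(z^{r+1}).
\]
Taking logarithms gives $\sum_i\lambda_i^d=\sum_i\mu_i^d+y_d$ for $1\leqslant d\leqslant r$.

It remains to locate the roots. The absolute values of the coefficients of $C$ sum to at most $\prod_i(1+|\mu_i|)\leqslant2^r$. So the polynomial part of $x^{-n}C(x)$ is bounded by $2^r$ on $[-1,1]$, for every $n\geqslant1$. On this interval,
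\[
|P(x)-C(x)|\leqslant2^r\sum_{n\geqslant1}|g_n|\leqslant2^{r+1}Y<2^{1-r}.
\]
Hence $P$ alternates in sign at the same $r+1$ points as $C$, and its $r$ roots all lie in $(-1,1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Angal} K.~Angal, R.~Ascoli, S.~X.~He, X.~He, L.~Post, A.~Oke Soe and O.~Zhukova. Deck reconstruction for restricted word classes. arXiv:2610.41110, 2026.

\bibitem{BBM} K.~Beauchard, A.~Busnot Laurent and F.~Marbach. Control theory and splitting methods. arXiv:2407.02127, 2024.

\bibitem{BACS} D.~W.~Berry, G.~Ahokas, R.~Cleve and B.~C.~Sanders. Efficient quantum algorithms for simulating sparse Hamiltonians. \emph{Comm. Math. Phys.} 270 (2007), 359--371.

\bibitem{BCCM} S.~Blanes, F.~Casas, P.~Chartier and A.~Murua. Optimized high-order splitting methods for some classes of parabolic equations. \emph{Math. Comp.} 82 (2013), 1559--1576.

\bibitem{BCM} S.~Blanes, F.~Casas and A.~Murua. Splitting methods for differential equations. \emph{Acta Numer.} 33 (2024), 1--161.

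\bibitem{CCDV} F.~Castella, P.~Chartier, S.~Descombes and G.~Vilmart. Splitting methods with complex times for parabolic equations. \emph{BIT} 49 (2009), 487--508.

\bibitem{CM} R.~P.~K.~Chan and A.~Murua. Extrapolation of symplectic methods for Hamiltonian problems. \emph{Appl. Numer. Math.} 34 (2000), 189--205.

\bibitem{CSTWZ} A.~M.~Childs, Y.~Su, M.~C.~Tran, N.~Wiebe and S.~Zhu. Theory of Trotter error with commutator scaling. \emph{Phys. Rev. X} 11 (2021), 011020.

\bibitem{CG} M.~Creutz and A.~Gocksch. Higher-order hybrid Monte Carlo algorithms. \emph{Phys. Rev. Lett.} 63 (1989), 9--12.

\bibitem{DS} M.~Dud\'ik and L.~J.~Schulman. Reconstruction from subsequences. \emph{J. Combin. Theory Ser. A} 103 (2003), 337--348.

\bibitem{GHR} T.~Gaven\v{c}iak, B.~Haeupler and V.~Rozho\v{n}. General constructions of permutation-fair dice. arXiv:2610.15421, 2026.

\bibitem{GRW} M.~Golafshan, M.~Rigo and M.~A.~Whiteland. Computing the $k$-binomial complexity of generalized Thue--Morse words. arXiv:2412.18425, 2024.

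\bibitem{HO} E.~Hansen and A.~Ostermann. High order splitting methods for analytic semigroups exist. \emph{BIT} 49 (2009), 527--542.

\bibitem{Krener} A.~J.~Krener. A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems. \emph{SIAM J. Control} 12 (1974), 43--52.

\bibitem{LC} G.~H.~Low and I.~L.~Chuang. Optimal Hamiltonian simulation by quantum signal processing. \emph{Phys. Rev. Lett.} 118 (2017), 010501.

\bibitem{LKW} G.~H.~Low, V.~Kliuchnikov and N.~Wiebe. Well-conditioned multiproduct Hamiltonian simulation. arXiv:1907.11679, 2019.

\bibitem{RS} M.~Rigo and P.~Salimov. Another generalization of abelian equivalence: binomial complexity of infinite words. \emph{Theoret. Comput. Sci.} 601 (2015), 47--57.

\bibitem{Sheng} Q.~Sheng. Solving linear partial differential equations by exponential splitting. \emph{IMA J. Numer. Anal.} 9 (1989), 199--212.

\bibitem{Stroud} A.~H.~Stroud. \emph{Approximate Calculation of Multiple Integrals}. Prentice-Hall, 1971.

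\bibitem{Sussmann} H.~J.~Sussmann. A general theorem on local controllability. \emph{SIAM J. Control Optim.} 25 (1987), 158--194.

\bibitem{Suz90} M.~Suzuki. Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations. \emph{Phys. Lett. A} 146 (1990), 319--323.

\bibitem{Suz91} M.~Suzuki. General theory of fractal path integrals with applications to many-body theories and statistical physics. \emph{J. Math. Phys.} 32 (1991), 400--407.

\bibitem{Yos} H.~Yoshida. Construction of higher order symplectic integrators. \emph{Phys. Lett. A} 150 (1990), 262--268.

\end{thebibliography}

\end{document}
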